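\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\done}{\hfill$\Box$\medskip}
\newcommand{\whp}{{\bf whp}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\wt}{\mathrm{wt}}
\title{The longest path near the phase transition -- exact large deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Krivelevich and Sudakov showed that for $p=\frac{1+\epsilon}{n}$ the random graph $G(n,p)$ has a path of length $\epsilon^2n/5$, except with exponentially small probability. We find the exponent, for this length and for every other multiple of $\epsilon^2n$. If $\epsilon\to0$ and $\epsilon^3n\to\infty$, then the longest path has length at most (respectively, at least) $x\epsilon^2n$ with probability $\exp\{-(I^{\mp}(x)+o(1))\epsilon^3n\}$. The rate functions are given by variational formulas involving one planar differential equation. The result holds for the longest cycle too, and it covers the critical and the barely subcritical random graph.
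\end{abstract}

\section{Introduction}

Erd\H os and R\'enyi \cite{ER} discovered that the component structure of $G(n,p)$ changes abruptly as $p$ passes $\frac1n$. Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that paths of linear length appear together with the giant component. Krivelevich and Sudakov \cite{KS} obtained both results from a short analysis of the Depth First Search. They showed that for small constant $\epsilon>0$ and $p=\frac{1+\epsilon}{n}$ there is \whp\footnote{With high probability, that is, with probability tending to one as $n\to\infty$.} a path of length $\epsilon^2n/5$. They also noted that their argument fails with probability at most $e^{-c(\epsilon)n}$.

Much is known about the typical length. \L uczak \cite{Lu} proved that near the critical point the longest cycle has length of order $\epsilon^2n$. Anastos \cite{An} and Kemkes and Wormald \cite{KW} placed the constant between $1.581$ and $1.74$; see also \cite[Open Question 5.1.3]{Kr}. For $p=c/n$, a law of large numbers was proved for large $c$ by Anastos and Frieze \cite{AF}, and recently for all $c$ by Bai, Wu and Yan \cite{BWY}. A central limit theorem holds for $c\ge20$ \cite{AEKP}. Exact large deviation rates are known for component sizes, by the work of O'Connell \cite{OC} and Puhalskii \cite{Pu}, but we know of no such result for the longest path.

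In this paper we determine both tails, on either side of the phase transition. Let $p=\frac{1+\theta\epsilon}{n}$, where $\theta\in\mathbb R$ is fixed, $\epsilon\to0$ and $\epsilon^3n\to\infty$. Let $L$ be the length of a longest path, or of a longest cycle, in $G(n,p)$. Theorem \ref{main} states that for every $x>0$,
$$
\Pr[L\le x\epsilon^2n]=e^{-(I^-(x)+o(1))\epsilon^3n},\qquad
\Pr[L\ge x\epsilon^2n]=e^{-(I^+(x)+o(1))\epsilon^3n},
$$
with $I^\pm$ given by (\ref{rate}). As $\epsilon$ may tend to zero arbitrarily slowly, the estimates also hold for constant $\epsilon$ and large $n$, with an error term that tends to zero with $\epsilon$.

For $\theta=1$ the two tails meet at $x=\frac34+\frac{\pi}{2\sqrt3}$, and $I^-(x)=\frac16-\Theta(x)$ as $x\to0$. For small $x$ the lower tail is attained by breaking the giant component into many pieces. For $\theta=-1$ there is a further threshold: $I^+(x)$ equals the first moment exponent $x$ if and only if $x\le\frac18$.

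We write $y^+=\max(y,0)$. Rounding is ignored where it does not matter.

\section{Main result}

The long paths of $G(n,p)$ lie essentially in its core, which is close to a cubic graph with subdivided edges. Most of the proof therefore concerns randomly weighted cubic graphs. We compute the exponential moments of a relaxation of the heaviest cycle (Lemmas \ref{ode} and \ref{laplace}), and show that the relaxation is accurate in expanders (Lemmas \ref{join} and \ref{exp}). We then count weighted cubic graphs by their heaviest cycle (Lemma \ref{volume}), and transfer the count to $G(n,p)$ (Lemma \ref{core}).

\subsection{A differential equation}

For $s<1$ consider the system
\begin{equation}\label{sys}
\dot u=u(v-1+s),\qquad \dot v=v-\frac{u^2+v^2}{2}.
\end{equation}
Its equilibria in the quadrant $u,v\ge0$ are the origin, the point $(0,2)$, and, if $|s|<1$, the point $E=(\sqrt{1-s^2},1-s)$. The origin is a saddle, and exactly one orbit with $u>0$ tends to it. We call this orbit the {\em separatrix}. Follow it backwards from the origin, and let $z(s)$ be the first point where $\dot u=\dot v$. If there is no such point, put $z(s)=E$. Define
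$$
Q_s(u,v)=(u+v)^3+2u^3+6uv^2-6(2-s)uv,\qquad M(s)=Q_s(z(s)),\qquad \lambda(s)=\frac13\ln\frac{8}{M(s)}.
$$

\begin{lemma}\label{ode}
Let $s_0=2/\sqrt5$ and $M_0(s)=(1-s)^2(4+2s)$.
\begin{enumerate}
\item The function $M$ is well defined and differentiable on $(-\infty,1)$. We have $M=M_0$ on $[s_0,1)$, $M>M_0$ on $(0,s_0)$, and $M(s)\ge(1-s/2)^3$ for $s\le0$. Also $\lambda(0)=0$ and $\lambda'(0)=\frac38+\frac{\pi}{4\sqrt3}$.
\item For a sequence $K\to\infty$, let $(u,v)$ be solutions of (\ref{sys}) on $[0,K]$ with $u>0$ and $\dot u,\dot v<0$ on $[0,K)$, with $\dot u(0)=\dot v(0)$, and with $v(K)=0$. Then
\begin{equation}\label{MK}
(u(0)+v(0))^3-s\int_0^Ke^{-st}(u^3+3uv^2)\,dt\ \longrightarrow\ M(s).
\end{equation}
\end{enumerate}
\end{lemma}

\Proof Write $f=-\dot u$, $g=-\dot v$ and $\Sigma=u+v$. Then $g-f=\Sigma^2/2-\Sigma+su$, and differentiation gives
\begin{align}
&\dot g=(1-v)g-uf,\qquad \tfrac{d}{dt}(g-f)=(1-\Sigma)(g-f)+(2-s-2\Sigma)f,\label{d1}\\
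&\tfrac{d}{dt}(g/f)=(2-s-2v)(g/f)-u\big(1+(g/f)^2\big),\label{d2}\\
&\tfrac{d}{dt}\big(e^{-st}(Q_s-\Sigma^3)\big)=se^{-st}(u^3+3uv^2).\label{d3}
\end{align}
Let $\Pi$ be the set of points of the quadrant, other than the origin, where $f=g$. On $\Pi$ the value of $\Sigma$ lies between $2$ and $2-2s$, so $\Pi$ is compact. The part of the quadrant where $g<f$ is bounded. We make two observations.

(a) If $-1<s<s_0$, an orbit with $f,g>0$ can stay close to $E$ only for a bounded time. Indeed $s<2\sqrt{1-s^2}$, so by (\ref{d2}) the angle $\arctan(g/f)$ decreases near $E$ at a rate bounded away from zero.

(b) A final segment of the separatrix on which $f,g\ge0$ meets $\Pi$ at most once. Such a meeting is transversal and has $\Sigma>1-s/2$. Indeed, near the origin $v\sim u^2/(6-4s)$, so $0<g<f$ there. At the last zero of $g-f$ we have $f>0$, and (\ref{d1}) gives $2-s-2\Sigma\le0$. Equality is impossible, since it would make the second derivative of $g-f$ positive. As $\Sigma$ is non-increasing, $g-f$ has negative derivative at each of its zeros, and so it has only one.

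1) Follow the separatrix backwards. By (\ref{d1}), $g$ stays positive as long as $g<f$. Hence the orbit either meets $\Pi$ or converges monotonically to an equilibrium with $u>0$, which must be $E$. For $s<s_0$ the second case is excluded by (a). Thus $z(s)$ is smooth for $s<s_0$, by transversality and the smooth dependence of stable manifolds on parameters. In this range (\ref{d3}) gives, along the orbit starting at $z(s)$,
\begin{equation}\label{Mint}
M(s)=\Sigma(0)^3-s\int_0^\infty e^{-st}(u^3+3uv^2)\,dt .
\end{equation}
Together with (b), this proves the bound for $s\le0$.

For $0<s<1$ we parametrize $\Pi$ by $\Sigma$:
$$
u=\frac{\Sigma(2-\Sigma)}{2s},\qquad v=\frac{\Sigma(\Sigma-2+2s)}{2s},\qquad \frac{dQ_s}{d\Sigma}=\frac{12f\,(2-s-2\Sigma)}{s}.
$$
The last identity holds because $\partial_uQ_s=6\Sigma(\Sigma-1+s)+12f$ and $\partial_vQ_s=6\Sigma(\Sigma-1)-12f$ on $\Pi$. We have $f>0$ exactly when $\Sigma<\Sigma_E:=1-s+\sqrt{1-s^2}$. So a meeting point satisfies $1-s/2<\Sigma<\Sigma_E$. For $s\ge s_0$ this interval is empty, and $M(s)=Q_s(E)=M_0(s)$. For $0<s<s_0$ the function $Q_s$ decreases on this interval, so $M>M_0$. As $s\uparrow s_0$ the interval has length $O(s_0-s)$, whence $M-M_0=O((s_0-s)^2)$. Thus $M$ is differentiable at $s_0$ too.

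For $s=0$ the separatrix is the ellipse $u^2=3v(2-v)$. On it $\dot v=-u^2/3$ and $u^3+3uv^2=6uv$. Hence $z(0)=(\frac32,\frac12)$ and $M(0)=8$. From $su=\Sigma-\Sigma^2/2$ we see that the derivative of $\Sigma(0)$ with respect to $s$ is $-\frac32$ at $s=0$. By (\ref{Mint}),
$$
M'(0)=-18-6\sqrt3\int_0^{1/2}\sqrt{\frac{v}{2-v}}\,dv=-9-2\sqrt3\,\pi,
$$
and $\lambda'(0)=-M'(0)/24$.

2) Pass to a subsequence along which the initial points converge to some $z\in\Pi$. The forward orbit of $z$ stays in the quadrant and has $f,g\ge0$, so it tends to an equilibrium.

This equilibrium is not $(0,2)$. Otherwise, for large $K$, the given solution would cross $v=1$ with $u<1$, and there $g<0$. If it is the origin, then $z=z(s)$ by (b). If it is $E$, then $s\ge s_0$ by (a). Moreover $v$ is non-increasing and at most $1-s$, so the orbit is constant and $z=E=z(s)$.

By (\ref{d3}), the left side of (\ref{MK}) equals $Q_s(u(0),v(0))-2e^{-sK}u(K)^3$. The last term tends to zero if $s>0$. If $s\le0$, the limiting orbit tends to the origin, so $v\le\frac12$ after a bounded time. Then $u(K)=O(e^{-(1/2-s)K})$, and again the last term tends to zero. \done

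\subsection{Weighted cubic graphs}

Take an even number $q$ of vertices, each with three {\em slots}. A pairing of the slots defines a cubic multigraph $\Gamma$ with $m=3q/2$ edges. Given non-negative edge weights $w$, let $W$ be their sum. An {\em odd vertex} of an edge set $H$ is a vertex of odd degree in $H$. Let $C$ be the largest weight of a cycle (zero if there is none), and let $P$ be the largest weight of an edge set with at most two odd vertices. For $K>0$ put
$$
\Phi_K=\max_H\big(w(H)-K\cdot\#\{\text{odd vertices of }H\}\big).
$$
Then $C\le P\le\Phi_K+2K$ and $0\le\Phi_K\le W$. Unless stated otherwise, expectations refer to a uniform pairing with independent exponential weights of mean one.

\begin{lemma}\label{laplace}
For every $s<1$,
$$
\lim_{K\to\infty}\limsup_{q\to\infty}\Big|\frac1m\ln\E e^{s\Phi_K}-\lambda(s)\Big|=0 .
$$
\end{lemma}

\Proof Fix $s$ and $K$; constants may depend on both. We enlarge the model. For $T\equiv q\pmod 2$, put {\em pins} $1,\dots,T$ into distinct random slots, and pair the other slots at random. A pin is an edge with only one end. The pin weights $\omega_j$ are independent and uniform on $[-K,K]$. Define $\Phi=\Phi_K$ as before, allowing pins in $H$.

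Let $Z_{q,T}=\E e^{s\Phi}$, and let $\tilde\E$ refer to the {\em tilted} law, which has density $e^{s\Phi}/Z_{q,T}$. Deleting an edge or a pin of weight $w$ lowers $\Phi$ by an amount in $[0,w^+]$. Hence $Z_{q,T+2}=\Theta(Z_{q,T})$. In Steps 1--3 we let $q,T\to\infty$ with $T=o(q)$.

\smallskip
{\em Step 1: pins hardly interact.} The {\em field} $\xi_j$ is the best value of a set containing pin $j$, not counting $\omega_j$, minus the best value of a set avoiding pin $j$. It lies in $[-K,K]$ and does not depend on $\omega_j$. Optimal sets contain pin $j$ if $\xi_j+\omega_j>0$, and avoid it if $\xi_j+\omega_j<0$.

If the weight of one pin is changed, an optimal set can be updated so that at most one other pin enters or leaves it. To see this, add a vertex $*$, let all pins end at $*$, and join $*$ to every vertex by an edge of weight $-K$. Then $\Phi$ is the largest weight of a subgraph with all degrees even. The symmetric difference of an old and a new optimum splits into cycles. A cycle avoiding the changed pin has opposite effects on the two optima, so we may flip it in the new optimum without loss. At most one cycle remains, and it has just two edges at $*$.

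Fix $k$. For $B\subseteq[k]$ and $j>k$, let $\xi_j^B$ be the field at $j$ when the pins of $[k]$ that are used must be exactly those of $B$. This constraint amounts to changing $k$ pin weights to $\pm2K$. So $-\omega_j$ lies strictly between $\xi_j$ and $\xi_j^B$ for at most $k$ indices $j$. The tilted law is symmetric in the pins, and under it the conditional density of $\omega_j$, given everything else, is bounded below. Therefore
\begin{equation}\label{pin}
\tilde\E|\xi_j^B-\xi_j|=O(k/T).
\end{equation}
Let $\Phi^B$ be the best value under the same constraint, not counting $\omega_1,\dots,\omega_k$. Adding the elements of $B$ one at a time and using (\ref{pin}), we get $\Phi^B=\Phi^\emptyset+\sum_{i\in B}\xi_i+o(1)$ in tilted probability.

\smallskip
{\em Step 2: attaching a gadget.} Define a random measure on $[-K,K]$ by
$$
\eta=\frac1T\sum_{j=1}^Te^{s(\xi_j^+-(\xi_j+\omega_j)^+)}\delta_{\xi_j}.
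$$
Its mass is bounded above and below, so it ranges over a weakly compact set.

Remove pins $1,\dots,k$ and attach to their slots a fixed gadget. It may consist of new vertices, new edges with independent exponential weights, and a pin of weight zero. Let $h(B)$ be the best value inside the gadget when exactly the slots of $B$ are used. The new optimum is $\Phi'=\max_B(\Phi^B+h(B))$. The new field at a pin $j>k$ lies between $\min_B\xi_j^B$ and $\max_B\xi_j^B$. So the measure $\eta'$, formed from these $T-k$ pins in the new graph, satisfies $\eta'-\eta\to0$ weakly, in tilted probability.

By Step 1 and the symmetry of the pins, for every continuous $\Psi$,
\begin{equation}\label{gadget}
\frac{\E[e^{s\Phi'}\Psi(\eta')]}{Z_{q,T}}
=\tilde\E\Big[\Psi(\eta)\int e^{s\left(\max_B\left(h(B)+\sum_{i\in B}y_i\right)-\sum_{i\le k}y_i^+\right)}\eta^{\otimes k}(dy)\Big]+o(1).
\end{equation}
Here we used dominated convergence: up to an additive constant, $\Phi'-\Phi$ lies between zero and the total new weight. For the same reasons we may insert, on both sides, a continuous function of the field at the zero-weight pin.

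To evaluate the integrals, let $\mu$ be the measure with density
$$
\varphi(x)=\int_{y\le x}e^{-(x-y)+s(x^+-y^+)}\eta(dy).
$$
It describes a field $y$ after the weight of one new edge has been added to it. Suppose a new vertex has a zero-weight pin and two edges, carrying fields $x_1,x_2$ in this sense. The best value is $x_1^++x_2^+$, since the pin corrects the parity. The field at the pin is
$$
x_1\star x_2=-\,\mathrm{sgn}(x_1x_2)\min(|x_1|,|x_2|,K).
$$
Let $\hat\eta$ be the image of $\mu\otimes\mu$ under $\star$, and put
$$
\langle\eta,\mu\rangle=\iint e^{s((x+y)^+-x^+-y^+)}\eta(dy)\,\mu(dx).
$$
The integral in (\ref{gadget}), averaged over the new weights, equals $\langle\eta,\mu\rangle$ for an edge joining two slots. It equals $\langle\hat\eta,\mu\rangle$ for a new vertex joined to three slots.

\smallskip
{\em Step 3: a fixed point equation.} Consider the model $(q,T)$ with the weight of pin 1 set to zero. It arises from the model $(q,T)$ by a gadget with $k=1$. Unless the vertex of pin 1 carries a loop or another pin, it also arises from the model $(q-1,T+1)$ by attaching a vertex with two edges and a zero-weight pin. The exceptional event has probability $O(T/q)$. Deleting that vertex shows that its contribution to $\E e^{s\Phi'}$ is $O(T/q)Z_{q-1,T+1}$. Hence, for all continuous $\phi$ and $\Psi$,
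$$
Z_{q,T}\Big(\tilde\E_{q,T}\Big[\Psi(\eta)\int\phi\,d\eta\Big]+o(1)\Big)
=Z_{q-1,T+1}\Big(\tilde\E_{q-1,T+1}\Big[\Psi(\eta)\int\phi\,d\hat\eta\Big]+o(1)\Big).
$$
Taking $\phi=\Psi=1$ gives $Z_{q-1,T+1}=\Theta(Z_{q,T})$. Pass to a subsequence along which $Z_{q-1,T+1}/Z_{q,T}\to\kappa$ and the two laws of $\eta$ converge to $\mathbb Q$ and $\mathbb Q'$. Then $(\int\phi\,d\eta)\,d\mathbb Q=\kappa(\int\phi\,d\hat\eta)\,d\mathbb Q'$ for every $\phi$. Comparing with $\phi=1$ shows that, $\mathbb Q$-almost surely, $\eta$ is proportional to $\hat\eta$. Since $\hat\eta$ is quadratic in $\eta$, some positive multiple of $\eta$ solves
\begin{equation}\label{fix}
\hat\eta=2\eta .
\end{equation}

Now start from the model $(q,T+6)$. Attaching three edges gives the model $(q,T)$. Attaching two vertices with three edges each gives the model $(q+2,T)$, up to an exceptional event that is negligible as above. Thus every limit point of $Z_{q+2,T}/Z_{q,T}$ has the form
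$$
\int\langle\hat\eta,\mu\rangle^2\,d\mathbb Q\ \Big/\int\langle\eta,\mu\rangle^3\,d\mathbb Q .
$$
The ratio of the two integrands is unchanged when $\eta$ is scaled. For a solution of (\ref{fix}) it equals $4/\langle\eta,\mu\rangle$.

\smallskip
{\em Step 4: solving the equation.} Let $\eta\ne0$ solve (\ref{fix}), and put $u(t)=\mu((t,\infty))$ and $v(t)=\mu((-\infty,-t))$. Then $u>0$ and $v(K)=0$. For $0\le t<K$,
$$
\eta((t,K])=uv,\qquad \eta([-K,-t))=\frac{u^2+v^2}{2}.
$$
The measure $\eta$ has an atom at $-K$ and none in $(-K,K)$, so $\varphi$ is positive and continuous on $(-K,K)$. By its definition, $d\varphi=d\eta-(1-s\mathbf 1_{x>0})\varphi\,dx$. Integrating over $(t,\infty)$ and over $(-\infty,-t)$, we see that $\dot u=-\varphi(t)$ and $\dot v=-\varphi(-t)$ satisfy (\ref{sys}). So $(u,v)$ meets the assumptions of Lemma \ref{ode}(2).

The integrand of $\langle\eta,\mu\rangle$ is $1$ if $xy\ge0$, and $1-s\int_0^{\min(|x|,|y|)}e^{-st}dt$ otherwise. Hence $2\langle\eta,\mu\rangle$ is the left side of (\ref{MK}). It follows that, given $\delta>0$, for all large $K$ every limit point of $Z_{q+2,T}/Z_{q,T}$ is within $\delta$ of $8/M(s)$.

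Consequently, for some fixed even $T$ the ratio is within $2\delta$ of $8/M(s)$ for all large even $q$. (Otherwise choose a violating $q\ge T^2$ for each $T$.) Multiplying these ratios, and using $Z_{q,T}=\Theta_T(Z_{q,0})$, we obtain the lemma. \done

By Lemma \ref{laplace} the function $\lambda$ is convex, so $\lambda'$ is continuous. Since $\Phi_K\le W$, we also have $e^{\lambda(s)}\ge1/(1-s)$ for $s\le0$.

\subsection{Joining paths in an expander}

Let $0<\gamma\le1$. A graph on $q$ vertices is a {\em $\gamma$-expander} if every vertex set $S$ has at least $\gamma\min(|S|,q-|S|)$ neighbors outside $S$.

\begin{lemma}\label{join}
Given $k_0$ disjoint paths in a $\gamma$-expander on $q$ vertices, there is a cycle, possibly empty, containing all but $O(\gamma^{-1}k_0^{1/3}q^{2/3})$ of their edges.
\end{lemma}

\Proof We may assume that the graph is simple. We maintain a disjoint union $F$ of $a$ non-trivial paths and $c$ cycles. Put $k=a+c$, $\rho=\lceil(q/k)^{1/3}\rceil$ and $d=\lceil15\rho^2/\gamma\rceil$. We stop when $F$ is empty or a single cycle. Each step deletes $O(d)$ edges, and either ends the process or decreases $2k+|a-c|$. This quantity lies between $2k$ and $3k$, so summing over its values proves the lemma.

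If some component has at most $2d$ edges, delete it. Otherwise, if $c\ge a+2$, delete one edge of a cycle. In the remaining case $a\ge k/3$. Orient the paths, and call the last $d$ vertices of a path its {\em tail}. Let $B$ consist of the vertices of all cycles, together with all tails if $a\ge c+2$ or $c=0$. Then $|B|\ge kd/3$.

Choose the first vertex of some path as the {\em active end} $x$. We allow three moves, each producing a new active end $y$:
\begin{itemize}
\item delete the edge $xy$ at the active end (a {\em retreat});
\item add an edge $xy$, where $y$ is currently uncovered;
\item add a new edge $xw$, where the {\em pivot} $w$ is an inner vertex of a path, and delete another edge $wy$ so that no cycle is created.
\end{itemize}
A sequence of moves {\em succeeds}, and stops, when the new active end is left isolated, lies in $B$, or has a neighbor in $B$.

Success completes the step. If the active end $x$ is isolated, the number of paths has dropped. If its path has at most $d$ edges, delete that path. Otherwise, as no edge inside $B$ has been deleted, $x\notin B$ and some edge $xw$ with $w\in B$ can be added. If $w$ is on a cycle, add $xw$ and delete a cycle edge at $w$; this lowers $c$ by one. If $w$ is in a tail, add $xw$ and delete the part of the tail beyond $w$; this lowers $a$ by one and raises $c$ by at most one.

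Suppose then that no sequence of at most $t_0=d+\rho(\rho+1)$ moves succeeds. Let $S_t$ be the set of active ends reachable in at most $t\le t_0$ moves, from any of the $a$ starting points. Then $S_t\cap B=\emptyset$, and retreating shows that $|S_d|\ge kd/3$. We need two facts, for $t+\rho+1\le t_0$. In both, $F$ denotes the graph before any moves.

First, let $w\notin S_{t+1}$ be a neighbor of $S_t$ that is not an end of a path of $F$. Then $w$ has an $F$-neighbor in $S_{t+1}$. Indeed, $w$ can be made a pivot within $t+1$ moves. It is never an active end, so on the first occasion when it is a pivot, the deleted edge belongs to $F$.

Second, every component $R$ of $F[S_{t+1+\rho}\cap V(F)]$ that meets $S_{t+1}$ has at least $\rho$ vertices. Suppose not. Follow a sequence of at most $t+1$ moves until the active end $x$ first lies in $R$. Every deleted edge contains the active end that its deletion creates. So no $F$-edge meeting $R$ has been deleted, except possibly one at $x$ in the last move. We can therefore retreat from $x$ along $F$. Within $\rho$ moves we either exhaust a path, which is a success, or leave $R$ along an $F$-edge, contrary to the definition of $R$.

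By these facts, at most $2k+2q/\rho\le4k\rho^2$ neighbors of $S_t$ lie outside $S_{t+1+\rho}$. For $t\ge d$, expansion gives
$$
|S_{t+1+\rho}|\ge|S_t|+\gamma kd/3-4k\rho^2\ge|S_t|+k\rho^2 .
$$
Hence $|S_{t_0}|>k\rho^3\ge q$, a contradiction. \done

Random pairings have few disjoint cycles. Consider a uniform pairing of any $2m$ of the $3q$ slots. There are at most $(8m)^l/j!$ potential families of $j$ disjoint cycles of total length $l$, and each appears with probability at most $(e/m)^l$. Thus
\begin{equation}\label{few}
\Pr\big[\text{there are }q/\sqrt{\ln q}\text{ disjoint cycles}\big]=e^{-\omega(q)} .
\end{equation}

\begin{lemma}\label{exp}
Fix $s\le0$ and $\gamma$. Let $\Gamma$ be a uniform pairing of all but $T$ prescribed slots of $q$ vertices. Then, uniformly in these slots,
$$
\E\big[e^{sC}\mathbf 1\{\Gamma\text{ is a $\gamma$-expander}\}\big]\le\exp\big\{\tfrac32(q-T)\lambda(s)+o(q)\big\}.
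$$
\end{lemma}

\Proof Fix $\delta>0$, then a large $b$, and then a large $K$. Let $w'_e\in[0,b)$ be $w_e$ reduced modulo $b$. The joint density of $w'$ is at most $(1-e^{-b})^{-m}\le e^{\delta q}$ times that of $w$.

A set attaining $\Phi_K(w')$ has at most $bm/K$ odd vertices. Delete from it one edge at each vertex of degree three, and then one edge of each cycle. Outside the event in (\ref{few}), we have deleted at most $bm/K+o(q)$ edges, and at most that many paths remain. In an expander, Lemma \ref{join} then gives $C(w)\ge C(w')\ge\Phi_K(w')-\delta q$. So the required expectation is at most $e^{O(\delta q)}\E e^{s\Phi_K(w)}+e^{-\omega(q)}$.

Form the kernel of $\Gamma$: take the 2-core, discard its cycle components, and suppress vertices of degree two. Give each kernel edge the weight of one edge of its path. This does not increase $\Phi_K$. Nor does it decrease the number of edges minus the number of vertices, so the kernel has at least $q-T$ vertices. Given its vertex set, the kernel is a uniform pairing, because permuting the slots of these vertices preserves the conditional law. Now apply Lemma \ref{laplace}, noting that $\lambda(s)\le0$, and let $\delta\to0$. \done

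\subsection{Counting weighted cubic graphs}

Let $N\to\infty$. Define a measure $\vol$ on weighted pairings $(\Gamma,w)$ of all even orders $q\ge0$, by giving each pairing Lebesgue measure on its weights, multiplied by $N^{-q/2}/(q!\,6^q)$. Put $\sigma(D)=\frac{\sqrt2}{3}D^{3/2}$. Since $2^m/(2m+1)\le(2m-1)!!/m!\le2^m$, the graphs of order $q$ with $W\le DN$ have volume
\begin{equation}\label{base}
\frac{(2m-1)!!}{N^{q/2}q!\,6^q}\cdot\frac{(DN)^m}{m!}=c_q\,\frac{(N\sigma(D))^q}{q!},\qquad \frac1{2m+1}\le c_q\le1 .
\end{equation}
If $h=h(w)\in[0,W]$ is homogeneous of degree one and $s<1$, integration along rays gives
\begin{equation}\label{ray}
\mathrm{Leb}\{w:W-sh\le DN\}=\frac{(DN)^m}{m!}\int e^{-W+sh}\,dw .
\end{equation}
For $\ell,x>0$ (with $\ell>x$ in the case of $S^+$) define
\begin{gather*}
S^+(\ell,x)=\inf_{0\le s<1}\sigma\big((\ell-sx)e^{\lambda(s)}\big),\qquad
S^-(\ell,x)=\inf_{s\le0}\sigma\big((\ell-sx)e^{\lambda(s)}\big),\\
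S^*(\ell,x)=\sup\Big\{\sum_{i=1}^kS^-(\ell_i,x):\ k\ge1,\ \ell_i>0,\ \sum_{i=1}^k\ell_i\le\ell\Big\}.
\end{gather*}
All three are homogeneous of degree $3/2$ and are at most $\sigma(\ell)$. Also $S^-(\ell,x)=\sigma(\ell)$ for $\ell\le x$, because $e^{\lambda(s)}\ge1/(1-s)$ for $s\le 0$.

\begin{lemma}\label{volume}
Fix $D,\ell,x,\delta>0$. The following hold for large $N$.
\begin{enumerate}
\item For fixed $s\in[0,1)$, $\vol\{W-sP\le DN\}\le\exp\{N(\sigma(De^{\lambda(s)})+\delta)\}$.
\item There is $\gamma>0$ such that the graphs with $W\le\ell N$, in which some set of at most $\gamma N$ edges meets every cycle of weight above $xN$, have volume at most $\exp\{N(S^*(\ell+\delta,x)+\delta)\}$.
\item For fixed $s<1$ there are sets ${\cal A}$ and ${\cal A}'$ of graphs of order $O(N)$, each of volume at least $\exp\{N(\sigma(De^{\lambda(s)})-\delta)\}$, on which $|W/N-D(1+s\lambda'(s))|\le\delta$. The graphs in ${\cal A}$ have $o(N)$ components and $P\le(D\lambda'(s)+\delta)N$. The graphs in ${\cal A}'$ have $C\ge(D\lambda'(s)-\delta)N$.
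\end{enumerate}
\end{lemma}

\Proof 1) Lemma \ref{laplace} and $P\le\Phi_K+2K$ give $\E e^{sP}\le e^{m\lambda(s)+o(m)}$. Use (\ref{ray}) and (\ref{base}), and sum over $q$.

2) By (\ref{base}), for a large constant $A$ the orders $q>AN$ contribute at most 1. So assume $q\le AN$. Choose $\beta$ small, and then $\gamma$ much smaller.

Delete the given edges, and start with all vertices in one part. As long as some part has more than $\beta q$ vertices and is not a $\gamma$-expander, split it along a violating set and delete the edges between the two sides. Their number is at most $3\gamma$ times the size of the smaller side. Each vertex is on the smaller side at most $1+\log_2(1/\beta)$ times. So in all we delete $t=O_\beta(\gamma N)$ edges.

Merge the parts of size at most $\beta q$ into {\em small} parts of size at most $2\beta q$, all but one of size above $\beta q$. We now have $k\le1+1/\beta$ parts, each of them small or a $\gamma$-expander. Let part $i$ have $q_i$ vertices and $m_i$ edges. Let $\ell_i$ be the least positive multiple of $\beta^2$ such that its weight $W_i$ is at most $\ell_iN$. Then $\sum\ell_i\le\ell+2\beta$.

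For a small part put $s_i=0$. For any other part choose $s_i\le0$ attaining $S^-(\ell_i,x)$ up to $\beta^2$. With $D_i=\ell_i-s_ix$, the heaviest cycle in part $i$ satisfies $W_i-s_iC_i\le D_iN$.

There are $N^{O(1)}$ choices for all these numbers. For each choice, we sum over the partition, the slots of the deleted edges, and the pairings. Using (\ref{ray}) in every part, we bound the volume by
$$
\binom{3q}{2t}(2\ell)^t\prod_{i=1}^k\frac{N^{q_i}(2D_i)^{m_i}E_i}{q_i!\,6^{q_i}} .
$$
Here $E_i=1$ for small parts, and $E_i$ is the bound of Lemma \ref{exp}, with $T\le2t$, for the others. The pairs $(D_i,s_i)$ come from a finite set that does not depend on $\gamma$, and $|m_i-\frac32q_i|\le t$. So for small $\gamma$ the bound is at most
$$
e^{\beta N}\prod_{i=1}^k\frac{\big(N\sigma(D_ie^{\lambda(s_i)})\big)^{q_i}}{q_i!}.
$$
The $i$-th factor is at most $\exp\{N(S^-(\ell_i,x)+\beta^2)\}$, unless part $i$ is small and $\ell_i>x$. There are at most $(\ell+1)/x$ such parts. Each contributes $e^{O(\beta\ln(1/\beta))N}$, since $q_i\le2\beta AN$. This proves the claim.

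3) Write $\lambda=\lambda(s)$ and $\lambda'=\lambda'(s)$. Let $q$ be an even integer nearest to $N\sigma(De^\lambda)$. Choose $\beta$ small, and then $K$ large. Rescaling the weights gives
$$
\E e^{s\Phi_K+bW}=(1-b)^{-m}\,\E\exp\Big\{\frac{s}{1-b}\,\Phi_{(1-b)K}\Big\}.
$$
By Lemma \ref{laplace} the limiting exponent is $\lambda(\frac s{1-b})-\ln(1-b)$. Its gradient at $(s,0)$ is $(\lambda',1+s\lambda')$. By the exponential Markov inequality and (\ref{few}), the following event has probability at least $\frac12$ under the law tilted by $e^{s\Phi_K}$:
$$
|\Phi_K/m-\lambda'|\le\beta,\qquad|W/m-1-s\lambda'|\le\beta,\qquad\text{there are fewer than }q/\sqrt{\ln q}\text{ disjoint cycles}.
$$
On this event $e^{-W+s\Phi_K}=e^{-m+O(\beta m)}$. So its Lebesgue measure, averaged over pairings, is at least $e^{m(1+\lambda-O(\beta))}$. Multiply all weights by $DN/m$. By (\ref{base}) and $P\le\Phi_K+2K$, the resulting set serves as ${\cal A}$.

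Each graph in ${\cal A}$ has an edge set $H$ of weight at least $D(\lambda'-\beta)N$ with $O(\beta m)$ odd vertices. Thus $|H|\le q+O(\beta m)$. Discard lightest edges until $|H|\le q$. This loses an $O(\beta)$ fraction of the weight and leaves $O(\beta m)$ odd vertices.

A {\em swap} exchanges the edge ends in two random slots, each edge keeping its weight. Swaps preserve $\vol$ and $W$. We turn $H$ into one cycle in three phases.
\begin{itemize}
\item While $H$ has $i\ge1$ vertices of degree three, it has at least $i/2$ vertices of degree at most one. Move an end of an $H$-edge from one of the former to one of the latter.
\item Next, while $H$ has $2i\ge2$ vertices of degree one, move the end at one of them to another.
\item Finally, while $H$ consists of $i+1\ge2$ cycles, exchange two ends in different cycles, which merges them.
\end{itemize}
In each phase $i$ starts at $O(\beta m)$, and a random swap lowers it by one in the stated way with probability $\Omega(i^2/m^2)$. So with probability $e^{-O(\beta\ln(1/\beta))m}$ the set $H$ becomes a cycle within $m$ swaps. Let ${\cal A}'$ be the set of graphs so reached. By invariance, $(m+1)\vol({\cal A}')\ge e^{-O(\beta\ln(1/\beta))m}\vol({\cal A})$. \done

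\subsection{The random graph}

From now on $G\sim G(n,p)$ with $p=\frac{1+\theta\epsilon}{n}$, where $\theta$ is fixed, $\epsilon\to0$ and $\epsilon^3n\to\infty$. Put $\tau=(1-p)/p$ and $N=\epsilon^3\tau=(1+o(1))\epsilon^3n$. Define
$$
\psi(\alpha)=\frac{\alpha^3}{3}+\frac{\theta\alpha^2}{2}-\frac{\theta^3}{6},\qquad J(\ell)=\max_{\alpha\ge0}\big(\alpha\ell-\psi(\alpha)\big).
$$
For $\ell>0$ the maximum is at the positive root of $\alpha(\alpha+\theta)=\ell$. The function $J$ is continuous and strictly increasing on $[0,\infty)$, and $J(\ell)\sim\frac23\ell^{3/2}$ as $\ell\to\infty$.

A component is {\em complex} if it has more edges than vertices. The {\em core} of $G$ is the 2-core of the union of its complex components. If a possible core $X$ has $a$ vertices and $a+r$ edges, we call $r$ its {\em excess} and put $\wt(X)=\tau^{-r}/|\mathrm{Aut}(X)|$.

Every core $X$ is represented by a pairing $\Gamma$ of order $2r$ with integer edge lengths $l_e\ge0$. The edges of length zero form a forest and are contracted, and the other edges are replaced by paths of length $l_e$. The automorphism group of $(\Gamma,l)$, acting on slots, embeds in $\mathrm{Aut}(X)$, since an automorphism of a tree fixing all leaves is trivial. So $X$ has at least $(2r)!\,6^{2r}/|\mathrm{Aut}(X)|$ representations. Let $\Omega(X)$ be the set of all $(\Gamma,w)$ such that $(\Gamma,\lfloor w/\epsilon\rfloor)$ represents $X$. These sets are disjoint for non-isomorphic $X$, and
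\begin{equation}\label{transfer}
\wt(X)\le\vol(\Omega(X)),\quad\text{with equality if $X$ has maximum degree three.}
\end{equation}

\begin{lemma}\label{core}
Fix $A>0$. Parts 1 and 2 hold uniformly over cores $X$ with $a=\ell\epsilon^2n$ vertices, $\ell\le A$.
\begin{enumerate}
\item For $0\le y\le A$, the probability that the core is isomorphic to $X$ and some path has at least $y\epsilon^2n$ edges outside it is at most $\wt(X)e^{-N(J(\ell+y)+o(1))}$.
\item If $\ell\ge1/A$, the core is isomorphic to $X$ with probability at least $\wt(X)e^{-N(J(\ell)+o(1))}$.
\item There is $A'$ such that, with probability at least $1-e^{-AN}$, the core has excess at most $A'N$ and at most $A'\epsilon^2n$ vertices.
\end{enumerate}
\end{lemma}

\Proof Let $Y=ze^Y$ be the exponential generating function of rooted trees. Those of unrooted trees and of connected unicyclic graphs are $U=Y-Y^2/2$ and $V=\sum_{j\ge3}Y^j/(2j)$; see \cite{JKLP}. Say that $G$ is {\em built on} a subgraph $X'$ if it arises from $X'$ by attaching a rooted tree to each vertex and adding tree and unicyclic components. The expected number of copies of $X'$ on which $G$ is built is
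$$
{\cal E}(R)=n!\,(1-p)^{\binom n2}\tau^{-n}\,[z^n]\,R(z)\,e^{\tau U(z)+V(z)},\qquad R=\frac{\tau^{|V(X')|-|E(X')|}\,Y^{|V(X')|}}{|\mathrm{Aut}(X')|}.
$$
Let $n^{-1/3}\le b\le\frac12$ and $z_0=(1-b)e^{b-1}$, so that $Y(z_0)=1-b$. We claim that for every series $R$ with non-negative coefficients,
\begin{equation}\label{boltz}
{\cal E}(R)\le O(1)\,R(z_0)\exp\big\{\epsilon^3n\,\psi(b/\epsilon)+O(n(\epsilon+b)^4)\big\}.
\end{equation}
Apply Cauchy's formula on the circle $z=z_0e^{it}$, $|t|\le\pi$. For $j\le b^{-2}$ the $j$-th term of $U(z_0)$ is $\Omega(j^{-5/2})$. The terms with $j\le\min(b^{-2},\pi/|t|)$ therefore give
$$
U(z_0)-\mathrm{Re}\,U(z)=\Omega\big(\min(t^2/b,|t|^{3/2})\big).
$$
So integration over $t$ gains a factor $O(\sqrt{b/n})$. This cancels $e^{V(z_0)}\le b^{-1/2}$ and the factor $\sqrt n$ of Stirling's formula. With $\zeta=\ln(n/\tau)=\theta\epsilon+O(\epsilon^2)$, the remaining exponent is
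$$
n\Big(\zeta-\sinh\zeta+\frac{(1-e^{-\zeta})b^2}{2}+\frac{b^3}{3}+O(b^4)\Big)+O(1),
$$
which proves (\ref{boltz}).

1) Fix $\alpha>0$, and put $b=\alpha\epsilon$, $h=\lceil1/\epsilon\rceil$ and $i=y\epsilon^2n$. It suffices to prove the bound $\wt(X)(1-b)^{a+i}e^{N(\psi(\alpha)+o(1))}$, as finitely many values of $\alpha$ approximate $J$ on $[0,2A]$. For $i\le5h$ the bound follows from (\ref{boltz}) with $X'=X$.

Otherwise, take a path as in the statement and trim $2h$ edges from each end. Take the complex components together with the component of this path, and repeatedly delete leaves not on the trimmed path. The resulting graph has $j\le2$ leaves, all of them ends of the trimmed path. Prolong it at each leaf by fewer than $h$ of the trimmed edges. We get $h^j$ subgraphs $X'$ on which $G$ is built, each with a tree of height at least $h$ attached at every leaf.

The generating function of such trees is $O(1/h)$ at $z_0$. This follows from Kolmogorov's estimate that a Poisson branching process of mean at most one reaches generation $h$ with probability $O(1/h)$. We apply (\ref{boltz}) and Markov's inequality, dividing by $h^j$. Thus each leaf contributes a factor $O(\epsilon^2)$.

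The graph $X'$ consists of $X$ and at least $i-4h$ further edges. The table lists their possible shapes, with the number of free path lengths and the extra factor coming from attachment points, excess or symmetry.
$$
\begin{array}{l|c|c|c}
\text{shape}&\text{leaves}&\text{lengths}&\text{extra factor}\\\hline
j\in\{1,2\}\text{ paths hanging from }X&j&j&a^j\\
\text{a subdivided claw hanging from }X&2&3&a\\
\text{a path component}&2&1&\tau\\
\text{a unicyclic component with }j\in\{1,2\}\text{ leaves}&j&2j&O(1)\\
\text{a cycle component}&0&1&O(\epsilon)
\end{array}
$$
Summing $(1-b)^{\text{total length}}$ over $k\le4$ lengths with total at least $i-4h$ gives at most $\epsilon^{-k}N^{O(1)}(1-b)^i$. Also $a=O(N/\epsilon)$ and $\tau=N/\epsilon^3$. In every row the powers of $\epsilon$ cancel. The total is at most $\wt(X)(1-b)^{a+i}N^{O(1)}$, as required.

2) There are $ak^{k-a-1}$ forests on $k$ vertices with $a$ given roots. So the probability that the core is isomorphic to $X$ and the complex components have $k$ vertices in total is
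$$
\wt(X)\binom nk\frac{k!}{(k-a)!}\,ak^{k-a-1}\tau^{-k}(1-p)^{\binom k2+k(n-k)}\,\pi_k ,
$$
where $\pi_k$ is the probability that $G(n-k,p)$ has no complex component. Let $\alpha>0$ satisfy $\alpha(\alpha+\theta)=\ell$, and let $k=(\theta+\alpha+o(1))\epsilon n$. Then $(n-k)p=1-(\alpha+o(1))\epsilon$, which is below the critical window, so $\pi_k\to1$ (see \cite[Chapter 5]{JLR}). By Stirling's formula the displayed expression is
$$
\wt(X)\,\Theta(ak^{-3/2})\exp\Big\{-N\Big(\frac{\ell^2}{2(\theta+\alpha)}+\frac{\alpha^3+\theta^3}{6}+o(1)\Big)\Big\}=\wt(X)\sqrt{\epsilon/n}\;e^{-N(J(\ell)+o(1))}.
$$
Now sum over $\sqrt{n/\epsilon}=o(\epsilon n)$ consecutive values of $k$.

3) Counting representations, the cores of excess $r$ satisfy
$$
\sum_X\wt(X)(1-b)^a\le\frac{(6r-1)!!}{(2r)!\,6^{2r}}\big(\tau(1-b)b^3\big)^{-r}=O(1)\Big(\frac{3r}{2e\tau(1-b)b^3}\Big)^r .
$$
Use (\ref{boltz}) with $b=(3r/n)^{1/3}$. If $\epsilon\le b\le\frac12$, the excess equals $r$ with probability $O(1)2^{-r}e^{O(r(b+\epsilon/b))}$. This is at most $e^{-r/2}$ for $A_1N\le r\le cn$, if $A_1$ is a large constant and $c$ is a small one.

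The excess is \whp\ $o(n)$ \cite[Chapter 5]{JLR}, and adding an edge changes it by at most one. By the Bernstein form of the bounded differences inequality \cite{Mc}, it exceeds $cn$ with probability $e^{-\Omega(n)}$.

For $r\le A_1N$, use (\ref{boltz}) with $b=2\epsilon$, the inequality $(1-2\epsilon)^a\le e^{-\epsilon a}(1-\epsilon)^a$, and the last display with $b=\epsilon$. They show that $r\le A_1N$ and $a>A'\epsilon^2n$ hold together with probability at most $e^{O(N)-A'N}$. Take $A'$ large. \done

We can now define the rate functions:
\begin{equation}\label{rate}
I^-(x)=\inf_{\ell>0}\big(J(\ell)-S^*(\ell,x)\big),\qquad I^+(x)=\inf_{\ell>x}\big(J(\ell)-S^+(\ell,x)\big).
\end{equation}
Both are continuous on $(0,\infty)$. Indeed, with $\ell=xy$ each expression takes the form $J(xy)-x^{3/2}S(y,1)$. Since $J(\ell)-\sigma(\ell)\to\infty$, only bounded $y$ matter, locally uniformly in $x$.

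\begin{thm}\label{main}
Fix $\theta\in\mathbb R$ and $x>0$. Let $\epsilon=\epsilon(n)\to0$ with $\epsilon^3n\to\infty$, and let $p=\frac{1+\theta\epsilon}{n}$. Let $L$ be the length of a longest path, or of a longest cycle, in $G(n,p)$. Then
\begin{enumerate}
\item $\Pr[L\ge x\epsilon^2n]=\exp\{-(I^+(x)+o(1))\epsilon^3n\}$;
\item $\Pr[L\le x\epsilon^2n]=\exp\{-(I^-(x)+o(1))\epsilon^3n\}$.
\end{enumerate}
\end{thm}

\Proof Let $\delta>0$ be small. By the continuity of $I^\pm$ and $J$, errors of order $\delta$ in their arguments are harmless.

For the upper bounds, Lemma \ref{core}(3) lets us assume that the core $X$ has excess $O(N)$ and $a=O(\epsilon^2n)$ vertices. Let $\ell_0$ be $a/(\epsilon^2n)$ rounded down to a multiple of $\delta$; it takes boundedly many values. On $\Omega(X)$ we have $W\le(\ell_0+\delta+o(1))N$.

For the lower bounds, suppose we have a set of weighted pairings of order $O(N)$ and of volume at least $e^{NS}$, on which $\Omega(N)\le W\le\ell N$. Add $3\epsilon$ to every weight. This preserves volume and changes the weight of any edge set by $o(N)$. Every resulting graph lies in $\Omega(X)$ for a simple core $X$ of maximum degree three. By (\ref{transfer}) and Lemma \ref{core}(2),
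\begin{equation}\label{low}
\Pr[\text{the core of $G$ is one of these $X$}]\ge e^{-N(J(\ell)-S+o(1))}.
\end{equation}

In both directions we use that a path of length $l$ in $X$ forces $P\ge\epsilon l$ on $\Omega(X)$. Indeed, it lifts to $\Gamma$, and the edges it uses wholly or partly form a trail.

1) It suffices to prove the upper bound for paths and the lower bound for cycles. Suppose $G$ has a path of length $(x+o(1))\epsilon^2n$. Its edges in the core form a subpath. Let $y$ be the number of its other edges, divided by $\epsilon^2n$ and rounded down to a multiple of $\delta$. On $\Omega(X)$ we have $P\ge(x-y-\delta-o(1))N$. Put $\ell=\ell_0+y+3\delta$. Then $\ell>x$, and $W-sP\le(\ell-sx)N$ for all $s\in[0,1)$. By Lemma \ref{core}(1), (\ref{transfer}) and Lemma \ref{volume}(1), each pair $(\ell_0,y)$ contributes probability at most
$$
\exp\{-N(J(\ell-3\delta)-S^+(\ell,x)-o(1))\}.
$$
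This gives the upper bound.

For the lower bound fix $\ell>x$. If $x\le\ell\lambda'(0)$, take $s=0$. Otherwise take $s\in(0,1)$ with
\begin{equation}\label{stat}
\lambda'(s)(\ell-sx)=x .
\end{equation}
Such an $s$ exists because $\lambda'$ is continuous and, by Lemma \ref{ode}(1), tends to infinity as $s\to1$. With $D=\ell-sx$ we have $D(1+s\lambda'(s))=\ell$, $D\lambda'(s)\ge x$ and $\sigma(De^{\lambda(s)})\ge S^+(\ell,x)$. Apply (\ref{low}) to the set ${\cal A}'$ of Lemma \ref{volume}(3). With probability at least $\exp\{-N(J(\ell+\delta)-S^+(\ell,x)+2\delta)\}$, the graph $G$ has a cycle of length at least $(x-2\delta)\epsilon^2n$.

2) Here it suffices to prove the upper bound for cycles and the lower bound for paths. Suppose all cycles of $X$ have length at most $(x+o(1))\epsilon^2n$, and let $(\Gamma,w)\in\Omega(X)$. A cycle of $\Gamma$ that touches no edge of weight below $\epsilon$ corresponds to a cycle of $X$. So its weight is at most $(x+\delta)N$.

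For every fixed $\gamma>0$, the graphs with $q,W=O(N)$ and at least $\gamma N/5$ edges of weight below $\epsilon$ have volume $e^{O(N)}\epsilon^{\gamma N/5}=e^{-\omega(N)}$. In the other graphs, at most $\gamma N$ edges touch an edge of weight below $\epsilon$, and Lemma \ref{volume}(2) applies. By Lemma \ref{core}(1) and (\ref{transfer}), each $\ell_0$ contributes probability at most
$$
\exp\{-N(J(\ell_0)-S^*(\ell_0+3\delta,x+\delta)-2\delta)\}.
$$
This gives the upper bound.

For the lower bound we first show that for every $\ell>0$ there are $s\le0$ and $D>0$ with
$$
0<D(1+s\lambda'(s))\le\ell,\qquad D\lambda'(s)\le x,\qquad\sigma(De^{\lambda(s)})\ge S^-(\ell,x)-\delta .
$$
If $x\ge\ell\lambda'(0)$, take $s=0$ and $D=\ell$. If (\ref{stat}) has a root $s<0$, take it, with $D=\ell-sx$. Otherwise $\lambda'(s)(\ell-sx)>x$ for all $s\le0$, and we take $D=x/\lambda'(s)$. Then $D(1+s\lambda'(s))=D+sx$ is at most $\ell$. It is at least $x$, by Lemma \ref{volume}(3) and $C\le W$. Hence $D/(\ell-sx)\to1$ as $s\to-\infty$, and a sufficiently negative $s$ works.

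Now fix $\ell_1,\dots,\ell_k>0$. Let ${\cal A}_1,\dots,{\cal A}_k$ be the sets ${\cal A}$ given by Lemma \ref{volume}(3) for these choices. Consider all disjoint unions of one graph from each, with the vertex labels distributed in all possible ways. A union has $o(N)$ components, so it arises in $e^{o(N)}$ ways. The unions therefore have volume at least $e^{-o(N)}\prod_i\vol({\cal A}_i)$. By (\ref{low}), with probability at least
$$
\exp\Big\{-N\Big(J\Big(\sum_i\ell_i+k\delta\Big)-\sum_iS^-(\ell_i,x)+3k\delta\Big)\Big\}
$$
the core comes from such a union. It then has no path longer than $(x+2\delta)\epsilon^2n$. Since $J$ is strictly increasing, parts 1 and 2 of Lemma \ref{core} show that, given any such core, \whp\ no path has $\delta\epsilon^2n$ edges outside it. In that case all paths of $G$ have length at most $(x+3\delta)\epsilon^2n$. Let $\delta\to0$ and optimize over $k$ and the $\ell_i$. \done

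\section{Discussion}

\noindent{\bf 1.} In the supercritical case the rate functions have the following properties.

\begin{thm}\label{super}
Let $\theta=1$ and $x_*=\frac34+\frac{\pi}{2\sqrt3}\approx1.657$. Then $I^-(x)>0$ for $x<x_*$, and $I^+(x)>0$ for $x>x_*$. Moreover $I^-(1/5)>1/20$, and as $x\to0$,
$$
\frac16-\Big(\frac49+o(1)\Big)x\le I^-(x)\le\frac16-\Big(\frac19-o(1)\Big)x .
$$
\end{thm}

\Proof Taking $\alpha=\sqrt{\ell/2}$ gives $J(\ell)-\sigma(\ell)\ge\frac16(\alpha-1)^2(2\alpha+1)$. Suppose $I^-(x)=0$. Along a minimizing sequence $\ell\to2$ and $\sum\sigma(\ell_i)\to\sigma(2)$, so the largest $\ell_i$ tends to $2$. Hence $(2-sx)e^{\lambda(s)}\ge2$ for all $s\le0$. Differentiating at zero gives $x\ge2\lambda'(0)=x_*$. In the same way, $I^+(x)=0$ implies $x\le x_*$.

Lemma \ref{ode}(1) gives $e^{\lambda(s)}\le2/(1-s/2)$ for $s\le0$. So $S^-(\ell,x)\le\sigma(\min(\ell,4x))\le\alpha\ell$, where now $\alpha=\sqrt{8x/9}$. Therefore $I^-(x)\ge-\psi(\alpha)=\frac16-\frac{\alpha^2}2-\frac{\alpha^3}3$, which yields both lower bounds. For the upper bound, use $J(\ell)\le\frac16+\frac{\ell^2}2$ and take $k=\lceil\sqrt{2/(9x)}\,\rceil$ pieces with $\ell_i=x$. \done

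Thus for small constant $\epsilon$ and large $n$, the path found in \cite{KS} is absent with probability less than $e^{-\epsilon^3n/20}$. Each piece in (\ref{rate}) contributes at most $\sigma(4x)$. So for small $x$ the lower tail rate can be approached only with $\Omega(x^{-1/2})$ pieces.

\medskip

\noindent{\bf 2.} For $p=\frac{1-\epsilon}n$ the expected number of paths of length $x\epsilon^2n$ is $ne^{-(x+o(1))\epsilon^3n}$. We can say exactly when $x$ is the true rate.

\begin{thm}\label{sub}
Let $\theta=-1$. Then $I^+(x)=x$ for $x\le\frac18$, and $I^+(x)>x$ for $x>\frac18$.
\end{thm}

\Proof For $\ell>x$ put $\rho=\sqrt{2(\ell-x)}$ and $s=2x/\ell-1$. If $s>0$, then
$$
S^+(\ell,x)\le\frac{4(\ell-sx)^{3/2}}{3\sqrt{M(s)}}\le\frac{4(\ell-sx)^{3/2}}{3\sqrt{M_0(s)}}=\rho\ell-\frac{\rho^3}3 .
$$
If $s\le0$, then $S^+(\ell,x)\le\sigma(\ell)\le\rho\ell-\rho^3/3$ as well. Taking $\alpha=1+\rho$ gives $J(\ell)\ge x+\rho\ell-\rho^3/3$. Equality holds only for $\ell=\rho(1+\rho)$, that is, for $s=(1+2x)^{-1/2}$. Hence $I^+(x)\ge x$.

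If $x>\frac18$, this $s$ is below $s_0$. Then $M(s)>M_0(s)$, and compactness gives $I^+(x)>x$. If $x\le\frac18$, then $M(s)=M_0(s)$ and $\lambda'(s)=\frac{1+s}{(1-s)(2+s)}$, so $s$ solves (\ref{stat}). Comparing parts 1 and 3 of Lemma \ref{volume} shows that a solution $s\in[0,1)$ of (\ref{stat}) attains the infimum defining $S^+$. So equality holds throughout. \done

The value $\frac18$ matches the threshold of Gaudio, Sandon, Xu and Yang \cite{GSXY} for recovering planted cycles, specialized to average degree $1-\epsilon$.

\medskip

\noindent{\bf 3.} For $\theta=0$ we have $J(\ell)=\frac23\ell^{3/2}$. By homogeneity $I^+(x)=\kappa x^{3/2}$, where $\kappa=I^+(1)\ge\frac{2-\sqrt2}3$. So in $G(n,1/n)$,
$$
\Pr[L\ge An^{1/3}]=\exp\{-(\kappa+o(1))A^{3/2}\}\qquad\text{whenever }1\ll A\ll n^{2/3}.
$$

\medskip

\noindent{\bf 4.} For constant $\epsilon$, Theorem \ref{main} gives the exponent only to leading order in $\epsilon$. We have not determined the exact rate for $p=c/n$ with $c$ fixed. There the core has many vertices of degree above three, and the integrality of the path lengths is no longer negligible.

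\medskip

\noindent{\bf 5.} Several of the ideas used here come from earlier work. The reduction to weighted cubic graphs goes back to \L uczak \cite{Lu}, and the enumeration follows \cite{JKLP}. Penalizing path ends is the relaxation used in \cite{BWY}. Splitting into several large components also occurs in the lower tail of the giant component \cite{OC,Pu}.

The non-rigorous cavity method was applied to long cycles by Marinari and Semerjian \cite{MS}, and to large deviations by Rivoire \cite{Ri}. Lemma \ref{laplace} combines the increment scheme of Aizenman, Sims and Starr \cite{ASS} with a version of pinning \cite{Mo,CKPZ}. A fixed point equation that reduces to differential equations with a threshold appears in the planted matching problem \cite{MMX}. The moves in Lemma \ref{join} are based on P\'osa's rotations \cite{Po}, which were used for families of paths in \cite{DMMPS}.

\end{document}
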